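\documentclass[12pt,letterpaper]{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\CE}{CE}
\DeclareMathOperator{\VR}{VR}
\DeclareMathOperator{\Int}{int}

\title{Uniform approximation and cell-like maps in dimension three}
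\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 57N60; Secondary 54C55, 57K30, 57S05}

\begin{document}

\begin{abstract}
We prove an approximation theorem for families of maps to a closed $3$-manifold $M$ whose constants do not depend on the parameter space. For each $\eps>0$ there is a $\delta>0$ such that every family of $\delta$-homotopy equivalences to $M$, defined on a smooth bundle of $3$-manifolds over a polyhedron of any dimension, is $\eps$-close to a family of diffeomorphisms. We deduce that the cell-like self-maps of $M$ can be approximated by diffeomorphisms depending continuously on the map, and that they form an absolute neighborhood retract. This answers, for closed $3$-manifolds, two questions about the closure of the homeomorphism group that date from the 1970s.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

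A basic principle of geometric topology says that a homotopy equivalence of manifolds with small enough control is close to a homeomorphism. For cell-like maps, whose control is arbitrarily small, it is due to Armentrout~\cite{Armentrout} and Siebenmann~\cite{Siebenmann}. The quantitative form is the $\alpha$-approximation theorem of Chapman and Ferry~\cite{CF}, which Jakobsche extended to dimension three~\cite{Jakobsche}. It follows that the space $\CE(M)$ of cell-like self-maps of a closed $3$-manifold is the closure of $\Homeo(M)$ in the uniform metric.

These theorems treat one map at a time. Can the approximating homeomorphism be chosen to depend continuously on the cell-like map? Is the closure of $\Homeo(M)$ an absolute neighborhood retract (ANR)? Both questions go back to work of Haver~\cite{HaverClosure,HaverDisk}, who answered the first for the $2$-disk. They belong to the circle of problems on spaces of homeomorphisms surveyed in~\cite{West}. We know of no published answer to either in dimension three.

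The difficulty is one of uniformity. Since $\Homeo(M)$ is locally contractible~\cite{Cernavskii,EK}, a family of maps over a polyhedron can be approximated one skeleton at a time. Each skeleton costs some control, so the resulting constants depend on the dimension of the polyhedron. Such estimates say nothing about the infinite-dimensional space $\CE(M)$.

\subsection*{Our contributions}

We show that in dimension three there is no need for this loss. Throughout, $M$ is a closed connected smooth $3$-manifold with a Riemannian distance $d$. We also write $d$ for the uniform distance between maps to $M$.

\subsubsection*{Approximation}

Our main result is a parametrized $\alpha$-approximation theorem in which $\delta$ depends only on $M$ and $\eps$.

\begin{theorem*}[Theorem~\ref{thm:main}, Corollary~\ref{cor:alpha}]
For each $\eps>0$ there is a $\delta>0$ with the following property. Let $E$ be a smooth bundle of closed $3$-manifolds over a locally finite polyhedron, and let $f:E\to M$ be a continuous map which is a $\delta$-equivalence on each fiber. Then there is a smooth trivialization $g:E\to M$ with $d(f,g)<\eps$.
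\end{theorem*}

\subsubsection*{Cell-like maps}

As a consequence, both questions above have positive answers.

\begin{theorem*}[Theorems~\ref{thm:continuous} and~\ref{thm:anr}]
For each $\eps>0$ there is a map $s:\CE(M)\to\Diff(M)$, continuous from the uniform topology to the $C^\infty$ topology, such that $d(s(f),f)<\eps$ for all $f$. Moreover, $\CE(M)$ is a retract of a uniform neighborhood in the space of all self-maps of $M$. In particular, $\CE(M)$ is an ANR.
\end{theorem*}

\subsubsection*{Bundles and persistent homology}

We give two further applications of the uniformity. A smooth $M$-bundle whose transition functions are $C^0$-close to the identity is trivial, with a threshold that is independent of the base (Corollary~\ref{cor:cocycle}). Also, the Vietoris-Rips persistent homology of the metric space $\Homeo(M)$ at one pair of scales gives the homology of $\Homeo(M)$ in all degrees (Corollary~\ref{cor:rips}).

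\subsubsection*{Tori in families}

The main new step is a splitting theorem (Theorem~\ref{thm:tori}). To a $3$-manifold with an approximate product structure $T^2\times(-3,3)$ we attach an open subset which is irreducible and which varies semicontinuously in families. By a theorem of Hatcher and Ivanov, the splitting tori in this subset form a weakly contractible space. We may therefore choose tori over all skeleta without ever enlarging the subset. The torus trick turns this into control in every direction. The splitting theorem is specific to dimension three, and we make no claim about higher dimensions.

\subsection*{Related work}

Haver showed that the closure of the homeomorphism group of a compact manifold is weakly locally contractible~\cite{HaverClosure}, and that monotone maps of the $2$-disk fixing the boundary can be canonically approximated by homeomorphisms~\cite{HaverDisk}. Hughes proved parametrized approximation theorems in high dimensions for finite-dimensional parameter spaces~\cite{Hughes}. The homeomorphism group itself was shown to be an ANR for surfaces by Luke and Mason~\cite{LM}, and for Hilbert cube manifolds by Ferry~\cite{Ferry} and by Toru\'nczyk. We compare the two ANR questions in Remark~\ref{rem:homeo}.

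The outline of Section~\ref{sec:handles} is that of Chapman and Ferry~\cite{CF}, who combine Kirby's torus trick~\cite{Kirby} with Siebenmann's inversion~\cite{Siebenmann}. Hamilton~\cite{Hamilton} and Jakobsche~\cite{Jakobsche} used Waldhausen's theorems~\cite{Waldhausen} to run the torus trick in dimension three for a single map. In their place we use the parametrized theorems of Hatcher~\cite{Hatcher76,Hatcher83,Hatcher99} and Ivanov~\cite{Ivanov}, together with a lemma of Weiss on microfibrations~\cite{Weiss}. Corollary~\ref{cor:rips} is an analogue of Hausmann's theorem on Riemannian manifolds~\cite{Hausmann}.

\section{Families of manifolds}\label{sec:families}

In this section we fix our terminology for families and record how we will find sections. A \emph{polyhedron} is a locally finite simplicial complex, with no bound on its dimension. A weakly contractible space is nonempty. We write $D^n$ for the closed unit ball in $\R^n$.

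\subsection{Families and bundles}

Our families are smooth along the fibers and continuous along the base.

\begin{definition}
Let $B$ be locally compact and metrizable. A \emph{family of manifolds} over $B$ is a locally compact metrizable space $E$ with a map $\pi:E\to B$ and an atlas of open embeddings $U\times\Omega\to E$ over $B$, where $U\subset B$ and $\Omega\subset\R^n$ are open. The transition maps are required to be smooth on fibers, with all fiberwise derivatives jointly continuous. A map with this regularity in charts is called \emph{smooth}. A \emph{smooth bundle} is a family that is smoothly isomorphic to a product, locally over $B$.
\end{definition}

We write $E_b$ for the fiber over $b$ and $f_b$ for the restriction of a map $f$ to $E_b$.

\begin{definition}
Let $E$ be a family over $B$, let $f:E\to N$ be a continuous map to a manifold, and let $O\subset N$ be open. Say that $f$ is \emph{standard over $O$} if $(\pi,f):f^{-1}(O)\to B\times O$ is a smooth isomorphism. Call $f$ a \emph{smooth trivialization} if it is standard over $N$.
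\end{definition}

\begin{lemma}\label{lem:product}
Let $E$ be a family over $A\times B$, where $A$ is compact. Let $b\in B$ and let $C\subset E|_{A\times\{b\}}$ be compact. Then there are open neighborhoods $\Omega$ of $C$ in $E|_{A\times\{b\}}$ and $U$ of $b$ in $B$, and a smooth open embedding $\Omega\times U\to E$ over $A\times U$ which is the inclusion on $\Omega\times\{b\}$.
\end{lemma}

\begin{proof}
Cover $C$ by finitely many charts. Using bump functions in these charts, we obtain a smooth map from a neighborhood of $C$ to some $\R^N$ which embeds each fiber. For $b'$ near $b$, nearest point projection from the fiber over $(a,b)$ to the fiber over $(a,b')$ is defined near $C$. It gives the required embedding.
\end{proof}

In particular we have Ehresmann's theorem: if $\pi$ is proper then $E$ is a smooth bundle. We also use its usual variants. They cover families with boundary, families that are trivialized outside a subset which is proper over $B$, and families containing a smooth family of compact submanifolds.

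\subsection{Sections}

A map $P\to B$ is a \emph{Serre microfibration} if, for every homotopy $D^j\times[0,1]\to B$, each lift on $D^j\times\{0\}$ extends to a lift on $D^j\times[0,\tau]$ for some $\tau>0$.

\begin{lemma}[{\cite[Lemma 2.2]{Weiss}}]\label{lem:weiss}
A Serre microfibration with weakly contractible fibers is a Serre fibration. Hence, if its base is a polyhedron, it has a section.
\end{lemma}

\section{Three-manifolds}\label{sec:three}

In this section we state the results on $3$-manifolds that we need, and derive a criterion for a bundle to be trivial.

\subsection{Single maps}

We start with the smoothing theorem in its relative form.

\begin{theorem}[\cite{Moise,Bing,Munkres}]\label{thm:smoothing}
Let $g$ be a homeomorphism of closed smooth $3$-manifolds which is a local diffeomorphism near a closed set $C$. Then $g$ is a uniform limit of diffeomorphisms that agree with $g$ on $C$.
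\end{theorem}

A map $f:N\to M$ is a \emph{$\delta$-equivalence} if there are a map $g:M\to N$, a homotopy $fg\simeq\id$ whose tracks have diameter less than $\delta$, and a homotopy $gf\simeq\id$ whose tracks have images under $f$ of diameter less than $\delta$. Since the Poincar\'e conjecture holds~\cite{MT}, Jakobsche's theorem takes the following form.

\begin{theorem}[\cite{Jakobsche}]\label{thm:jakobsche}
For each $\eps>0$ there is a $\delta>0$ such that every $\delta$-equivalence from a closed $3$-manifold to $M$ is within $\eps$ of a homeomorphism.
\end{theorem}

A map is \emph{cell-like} if the preimage of each point is nonempty and is contractible in each of its neighborhoods. A map of closed manifolds is cell-like if and only if it is a $\delta$-equivalence for all $\delta>0$; see~\cite{Lacher}. Uniform limits of homeomorphisms have this property. Thus, by Theorem~\ref{thm:jakobsche}, $\CE(M)$ is the closure of $\Homeo(M)$ in the space $\Map(M,M)$ of continuous self-maps.

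\subsection{Spaces of tori}

We give sets of smooth submanifolds the $C^\infty$ topology.

\begin{theorem}[{\cite[Sections 3 and 5]{Waldhausen}}]\label{thm:waldhausen}
A smooth embedding $T^2\to T^2\times\R$ which is homotopic to $z\mapsto(z,0)$ is carried to this embedding by a compactly supported ambient isotopy.
\end{theorem}

\begin{theorem}[{\cite[Theorem 1(a)]{Hatcher99}}]\label{thm:hatcher-tori}
Let $N$ be a compact connected orientable irreducible $3$-manifold with nonempty boundary, and let $S\subset\Int N$ be a $\pi_1$-injective torus. Then the path component of $S$ in the space of smooth tori in $\Int N$ is weakly contractible.
\end{theorem}

\subsection{Spaces of diffeomorphisms}

Let $X$ be $T^2$ or $\R^k\times T^{3-k}$, with $0\le k\le2$. Let $X_\infty=\{\abs x\ge5\}$, where $x$ is the coordinate in $\R^k$. This set is empty when $X$ is a torus. Let $\Map_0(X)$ be the space of self-maps of $X$ which are the identity on $X_\infty$ and are homotopic to the identity relative to $X_\infty$. Let $\Diff_0(X)$ be the group of diffeomorphisms in $\Map_0(X)$, with the $C^\infty$ topology.

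\begin{theorem}\label{thm:diff}
\leavevmode
\begin{enumerate}
\item\label{it:support} The diffeomorphisms of a $3$-manifold that are supported in a given smooth ball, or in a given smooth solid torus, form a weakly contractible group.
\item\label{it:torus} The inclusion $\Diff_0(X)\to\Map_0(X)$ is a weak homotopy equivalence.
\end{enumerate}
\end{theorem}

For the ball this is the Smale conjecture~\cite{Hatcher83}, and for $T^2$ it is in~\cite{EE}. The other cases follow from~\cite{Waldhausen} on $\pi_0$ and from~\cite{Hatcher76,Ivanov} on higher homotopy groups; see~\cite[Theorem 2]{Hatcher99}. In \eqref{it:torus}, both spaces are equivalent to the group of translations if $X$ is a torus, and both are weakly contractible otherwise.

\begin{lemma}\label{lem:trivial}
Let $E$ be a smooth bundle over a polyhedron $B$, whose fiber is $X$ and whose transition functions are the identity on $X_\infty$. Let $f:E\to X$ be continuous and equal to the projection on $B\times X_\infty$. Suppose that for each $b$ there is a diffeomorphism $\tau:X\to E_b$, equal to the identity on $X_\infty$, with $f_b\tau\in\Map_0(X)$. Then there is a smooth family $\tau_b$ of such diffeomorphisms for which the map $B\to\Map_0(X)$, $b\mapsto f_b\tau_b$, is homotopic to the constant map at the identity.
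\end{lemma}

\begin{proof}
The pairs $(b,\tau)$ form a principal $\Diff_0(X)$-bundle $P\to B$. By Theorem~\ref{thm:diff}\eqref{it:torus}, the map $P\to B\times\Map_0(X)$ given by $(b,\tau)\mapsto(b,f_b\tau)$ is a weak equivalence on each fiber. Since $B$ is a polyhedron, the section $b\mapsto(b,\id)$ lifts, up to a homotopy of sections, to a section of $P$.
\end{proof}

\section{Tori in families}\label{sec:tori}

In this section we split a family of approximate products along a family of tori. The numerical hypothesis does not involve the base.

\begin{definition}\label{def:collar}
Let $V$ be a smooth $3$-manifold and let $(q,t):V\to T^2\times(-3,3)$ be continuous. A \emph{product chart} for $(q,t)$ is a smooth embedding $h:T^2\times(-2,2)\to V$ such that
\begin{enumerate}
\item the image of $h$ contains $\{\abs t\le1\}$,
\item $\abs{t(h(z,s))-s}<0.1$ for all $(z,s)$, and
\item $z\mapsto q(h(z,0))$ is homotopic to the identity of $T^2$.
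\end{enumerate}
\end{definition}

\begin{theorem}[Splitting Theorem]\label{thm:tori}
Let $E$ be a family of $3$-manifolds over a polyhedron $B$. Let $(q,t):E\to T^2\times(-3,3)$ be a continuous map such that $(\pi,q,t)$ is proper and each fiber has a product chart. Then there is a smooth family of embeddings $e_b:T^2\to E_b$ with the following property. For each $b$ and each product chart $h$ of $E_b$, there is a diffeomorphism $\varphi$ of $T^2\times(-2,2)$, compactly supported in $T^2\times(-1,1)$, such that $e_b(z)=h\varphi(z,0)$.
\end{theorem}

Note that the product charts are not assumed to vary continuously. We keep these hypotheses for the rest of the section. For a product chart $h$ we write $h[r]$ for $h(T^2\times(-r,r))$.

\subsection{An irreducible region}

The region $\{\abs t<\frac12\}$ need not be irreducible, since its complement may have small components. We fill these in without using a product chart.

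\begin{definition}
Let $P^+$ be the union of all compact connected sets $C$, each contained in a fiber of $E$, such that $1\in t(C)\subset[\frac12,1]$. Define $P^-$ in the same way using $-t$. Let
\[
W=\{\abs t<1\}\setminus(P^+\cup P^-).
\]
\end{definition}

\begin{lemma}\label{lem:W}
The set $W$ is open in $E$. For each $b$ and each product chart $h$ of $E_b$,
\begin{equation}\label{eq:nested}
E_b\cap\{\abs t<0.3\}\subset h[0.4]\subset W_b\subset h[0.6].
\end{equation}
Every smooth $2$-sphere in $W_b$ bounds a ball in $W_b$.
\end{lemma}

\begin{proof}
Let $v_n\in P^+$ converge to $v$, and choose sets $C_n\ni v_n$ as in the definition. By properness they lie in a common compact set, so a subsequence converges in the Hausdorff metric. Its limit is connected, lies in the fiber of $v$, and shows that $v\in P^+$. Thus $P^+$ is closed. So is $P^-$, and hence $W$ is open.

The first two inclusions in \eqref{eq:nested} follow from Definition~\ref{def:collar}, because $W$ contains $\{\abs t<\frac12\}$. For the third, write a point of $W_b$ as $h(z,s)$ and suppose that $s\ge0.6$. Along the path $s'\mapsto h(z,s')$, for $s\le s'<2$, the function $t$ stays above $\frac12$, starts below $1$, and eventually exceeds $1$. The part of this path up to the first point with $t=1$ lies in $P^+$, which is a contradiction. The case $s\le-0.6$ is the same.

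Let $S\subset W_b$ be a sphere. Since $T^2\times\R$ is irreducible, $S$ bounds a ball $D\subset h[0.6]$, and $\abs t<0.7$ on $D$. Each set $C$ in the definition of $P^\pm$ is connected, misses $S$, and has a point outside $D$. So it misses $D$. Therefore $D\subset W_b$.
\end{proof}

\subsection{The space of splitting tori}

Next we single out one component of the space of tori in $W_b$.

\begin{definition}
Call a smooth torus $S\subset E_b$ \emph{central} if $\abs t<0.3$ on $S$ and $q:S\to T^2$ is a homotopy equivalence. Let $\cT_b$ be the space of smooth tori in $W_b$ that are isotopic in $W_b$ to a central torus.
\end{definition}

\begin{lemma}\label{lem:contractible}
Each $\cT_b$ is weakly contractible.
\end{lemma}

\begin{proof}
Let $h$ be a product chart. The torus $h(T^2\times\{0\})$ is central. Any central torus lies in $h[0.4]$, and its inclusion into $h[0.4]$ is a homotopy equivalence. Every self-equivalence of $T^2$ is homotopic to a diffeomorphism, so by Theorem~\ref{thm:waldhausen} all central tori are isotopic in $h[0.4]\subset W_b$. Hence $\cT_b$ is nonempty and path connected.

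A map from a sphere to $\cT_b$, based at $h(T^2\times\{0\})$, sweeps out a compact connected subset of $W_b$. This subset lies in the interior of a compact connected smooth $3$-dimensional submanifold $N_0\subset W_b$. Let $N$ be the union of $N_0$ with those components of $h[2]\setminus\Int N_0$ that are compact and contained in $W_b$. A sphere in $\Int N$ bounds a ball $D\subset W_b$ by Lemma~\ref{lem:W}. A component of $h[2]\setminus\Int N$ that met $D$ would be contained in $D$, and so would have been added to $N_0$. Thus $D\subset N$, and $N$ is irreducible.

Since $N\subset h[2]$, it is orientable, it has nonempty boundary, and $h(T^2\times\{0\})$ is $\pi_1$-injective in it. By Theorem~\ref{thm:hatcher-tori}, our map is null-homotopic through tori in $N$.
\end{proof}

Topologize the set of all pairs $(b,S)$, where $S\subset E_b$ is a smooth torus, using the product neighborhoods of Lemma~\ref{lem:product}. Let $\cT$ be the subspace on which $S\in\cT_b$.

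\begin{lemma}\label{lem:micro}
The projection $\cT\to B$ is a Serre microfibration.
\end{lemma}

\begin{proof}
We first show that $\cT$ is open in the space of all pairs. Let $S\in\cT_b$. Choose an isotopy in $W_b$ from $S$ to a central torus, and a product neighborhood of its track. Since $W$ is open, the copy of this isotopy in a nearby fiber $E_{b'}$ lies in $W_{b'}$, and it still ends at a central torus. Tori sufficiently close to the copy of $S$ are isotopic to it in $W_{b'}$. This proves openness.

Now take a homotopy $D^j\times[0,1]\to B$ with a lift to $\cT$ at time $0$. Pull $E$ back along the homotopy, and apply Lemma~\ref{lem:product} with $A=D^j$ to the union of the given tori. This extends the family of tori for a short time. As $\cT$ is open and $D^j$ is compact, the extension stays in $\cT$ for a short time.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
By Lemmas~\ref{lem:weiss}, \ref{lem:contractible} and~\ref{lem:micro}, the map $\cT\to B$ has a section. This section is a smooth bundle of tori $S_b\subset W_b$, and each $q:S_b\to T^2$ is a homotopy equivalence. Lemma~\ref{lem:trivial} gives a smooth family of parametrizations $e_b:T^2\to S_b$ with $qe_b\simeq\id$. If $h$ is a product chart, then $h^{-1}e_b$ takes values in $T^2\times(-0.6,0.6)$ by \eqref{eq:nested}, and it is homotopic to $z\mapsto(z,0)$. Theorem~\ref{thm:waldhausen} provides $\varphi$.
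\end{proof}

\section{Handles}\label{sec:handles}

In this section we make a family of maps standard over one more handle, while keeping each map close to a diffeomorphism. From now on, $E$ denotes a smooth bundle of closed $3$-manifolds over a polyhedron $B$. No constant will depend on $E$ or $B$.

\begin{definition}
Let $O\subset M$ be open and let $\delta>0$. A continuous map $f:E\to M$ is a \emph{$(\delta,O)$-map} if it is standard over $O$ and for each $b$ there is a diffeomorphism $h:M\to E_b$ with $d(fh,\id)<\delta$ and $fh=\id$ on $O$. Call such an $h$ a \emph{$\delta$-inverse} of $f_b$.
\end{definition}

Let $k+m=3$. Fix a smooth open embedding of $\R^3=\R^k\times\R^m$ in $M$, call its image $U$, and use the coordinates $(x,y)$ on $U$. Let $K_r=5D^k\times rD^m$. When $k=0$ we have $\abs x=0$, and when $m=0$ we have $\abs y=0$.

\begin{proposition}\label{prop:handle}
Let $O,O'\subset M$ be open sets such that $O$ contains $\{\abs x>1\}$ and the closure of $O'$ is contained in
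\[
O^+=(O\setminus K_1)\cup\{\abs y<\tfrac14\}.
\]
For each $\delta'>0$ there is a $\delta>0$ with the following property. For every $(\delta,O)$-map $f:E\to M$ there is a $(\delta',O')$-map $E\to M$ which agrees with $f$ outside $f^{-1}(U)$ and sends $f^{-1}(U)$ into $U$.
\end{proposition}

The case $k=3$ is short and is given at the end of the section. Until then we assume that $m\ge1$.

\subsection{Fixed data}\label{sec:data}

We first make some choices that do not depend on $f$ or $\delta'$. Let $\nu(y)=y/\abs y^2$ be the inversion of $\R^m\setminus\{0\}$. Choose a smooth function $\lambda:(0,\infty)\to(0,1]$ that equals $1$ on $(0,2]$ and tends to $0$ at infinity. Choose a decreasing diffeomorphism $\mu:(0,\infty)\to(\frac14,\infty)$ with $\mu(s)=1/s$ for $s\le2$. Define
\[
J(x,y)=\bigl(\lambda(\abs y)\,x,\ \mu(\abs y)\,y/\abs y\bigr).
\]
This is a diffeomorphism from $\{y\ne0\}$ to $\{\abs y>\frac14\}$. It preserves the shell
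\[
A=\{\tfrac12<\abs y<2\},
\]
on which it equals $\id\times\nu$. On the set $\{\abs x\le6,\ \abs y\ge\frac12\}$, the map $J$ extends continuously to the radial compactification in $y$, by $(x,\infty\cdot e)\mapsto(0,e/4)$. Thus $J$ is bounded and uniformly continuous on this set. Also, for sequences in this set,
\begin{equation}\label{eq:J}
\abs{J(z_n)-J(z_n')}\to0\quad\text{if $z_n\to\infty$ and $\abs{z_n-z_n'}$ is bounded.}
\end{equation}

Let $T^m=\R^m/10\Z^m$ and $X=\R^k\times T^m$, with their flat metrics. We write $p$ for both universal covering maps. A punctured torus is open and parallelizable, so there is an immersion $\alpha:T^m\setminus\{*\}\to\R^m$~\cite{Hirsch}. After composing with a diffeomorphism of $T^m$ and an affine map of $\R^m$, we may assume that $\alpha p$ is defined and equal to the identity on $3D^m$.

The compact set $\{*\}\cup\alpha^{-1}(0)$ is countable and can accumulate only at $*$. So it is covered by the interiors of finitely many disjoint closed round balls $\Delta_0,\dots,\Delta_\ell$ of radius at most $\frac12$, where $\Delta_0=p(\frac12D^m)$ and the other balls miss $p(2D^m)$. Choose successively smaller concentric balls $\Delta_i'$ and $\Delta_i''$ whose interiors still cover this set. We obtain nested cells in $X$,
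\[
Z_i=2D^k\times\Delta_i'',\qquad C_i=3D^k\times\Delta_i',\qquad C_i^+=4D^k\times\Delta_i.
\]
The cells $C_i^+$ are disjoint and miss $p(A)$. On $X_1=\R^k\times(T^m\setminus\bigcup_i\Delta_i'')$ we have the local diffeomorphism
\[
I=\id\times\nu\alpha:X_1\to U,\qquad\text{with }Ip=J\text{ on }A.
\]

Finally, choose smooth solid tori $L_i$ with $Z_i\subset\Int L_i$ and $L_i\subset\Int C_i$, for example by adding a handle to a ball around $Z_i$. Choose a two-sided collar $T^2\times[-3,3]$ of $\partial L_i$ in $\Int C_i\setminus Z_i$. Let $Y=X\setminus\bigcup_i\Int L_i$, and let $Y^+$ be the union of $Y$ and these collars.

\subsection{Wrapping}

We now construct periodic maps of $\R^3$ that contain an inverted copy of $f$ over the shell.

\begin{lemma}\label{lem:wrap}
For each $0<\eta'<\frac16$ there is a $\delta>0$ with the following property. For every $(\delta,O)$-map $f:E\to M$ there are a continuous family of maps $u_b:\R^3\to\R^3$ and a smooth isomorphism over $B$,
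\[
\Psi:\{(b,z)\mid u_b(z)\in A\}\to f^{-1}(A),
\]
such that the following hold.
\begin{enumerate}
\item\label{it:periodic} Each $u_b$ commutes with translation by $10\Z^m$, is the identity on $\{\abs x\ge5\}$, and sends $\{\abs x<5\}$ into itself.
\item\label{it:copy} $f\Psi(b,z)=Ju_b(z)$.
\item\label{it:w} For each $b$ and each $\delta$-inverse $h$ of $f_b$, there is a homeomorphism $w$ of $\R^3$ that is within $\eta'$ of $u_b$, has the properties in \eqref{it:periodic}, and satisfies $Jw(z)=h^{-1}\Psi(b,z)$ whenever $u_b(z)\in\{\frac23\le\abs y\le\frac43\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a homeomorphism $\sigma$ of $X$, supported in the interiors of the $C_i^+$, such that each $\sigma(C_i)$ has diameter less than $\eta'$. Choose $0<\eta<\frac16$ such that $\sigma$ sends pairs of points at distance less than $\eta$ to pairs at distance less than $\eta'$. We will also take $\eta$ small, and then $\delta$ small, in terms of the data of Section~\ref{sec:data}.

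\emph{Step 1: pulling back.}
Consider $\{(z,v)\in X_1\times E\mid I(z)=f(v)\}$. Its projection to $E$ is a local homeomorphism, which makes it a family of smooth manifolds. Its projection to $X_1$ is standard over $X_1\cap\{\abs x>1\}$. We may therefore glue it to the product family $B\times\{z\in X\mid\abs x>2\}$. The result is a family $E^\circ$ with a map $f^\circ:E^\circ\to X\setminus\bigcup_iZ_i$ such that $(\pi,f^\circ)$ is proper.

Let $h$ be a $\delta$-inverse of $f_b$. Fix an open neighborhood $Y'$ of $Y^+$ whose closure misses the $Z_i$. The part of this closure with $\abs x\le2$ is a compact subset of $X_1$. For small $\eta$, the map $I$ is injective on the $3\eta$-ball about each point $z$ of this compact set. For small $\delta$, the image of the $\eta$-ball about $z$ contains the $\delta$-ball about $I(z)$. For $z\in Y'$ with $\abs x\le2$, define
\[
h^\circ(z)=(z',hI(z)),
\]
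where $z'$ is the unique point within $\eta$ of $z$ with $I(z')=fhI(z)$. If $\abs x>1$ then $z'=z$. So $h^\circ$ extends by the standard identification to a local diffeomorphism $Y'\to E_b^\circ$, and $f^\circ h^\circ$ is within $\eta$ of the inclusion.

The map $h^\circ$ is injective, because two points with the same image are within $2\eta$ of each other and have the same image under $I$. Its image contains every point over $Y^+$. This is clear where $\abs x>1$. For any other point $(z',v)$ over $Y^+$, the point $h^{-1}(v)$ is within $\delta$ of $I(z')$. It therefore equals $I(z)$ for some $z\in Y'$ within $\eta$ of $z'$, and $h^\circ(z)=(z',v)$.

\emph{Step 2: filling the holes.}
For small $\eta$, the map $h^\circ$ restricts to a product chart over each of the collars. Theorem~\ref{thm:tori} gives smooth families of embeddings $e_{b,i}:\partial L_i\to E_b^\circ$. For each $b$ and $h$ there is a diffeomorphism $\varphi$ of $Y'$, supported in the parts $T^2\times(-1,1)$ of the collars, with $h^\circ\varphi=e_{b,i}$ on $\partial L_i$.

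Let $Y_b=h^\circ\varphi(Y)$. This is a connected submanifold, closed in $E_b^\circ$ and bounded by the chosen tori. It contains every point of $E_b^\circ$ over $X\setminus\bigcup_iC_i$. These properties determine it, so it does not depend on $h$ or $\varphi$. By Lemma~\ref{lem:product}, the $Y_b$ form a family of manifolds with boundary. Using fiberwise collars, attach $B\times L_i$ to this family along $e_{b,i}$. By Ehresmann's theorem we obtain a smooth bundle $\hat E$, trivialized over $X_\infty$.

The map $(b,z)\mapsto f^\circ e_{b,i}(z)$ takes values in the cell $C_i$, so by Tietze's theorem it extends to a map $B\times L_i\to C_i$. Together with $f^\circ$, these extensions define $\hat f:\hat E\to X$. Over $X\setminus\bigcup_iC_i$, the pairs $(\hat E,\hat f)$ and $(E^\circ,f^\circ)$ agree.

Let $\hat h:X\to\hat E_b$ be $h^\circ\varphi$ on $Y$ and the identity on each $L_i$. By uniqueness of collars, we may choose $\varphi$ so that $\hat h$ is a diffeomorphism. For each $z\in X$,
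\begin{equation}\label{eq:alternative}
\text{either $\hat f\hat h(z)$ is within $\eta$ of $z$, or both points lie in one $C_i$.}
\end{equation}
Indeed, the second alternative holds if $z$ lies in $L_i$ or in the support of $\varphi$, and the first holds otherwise.

\emph{Step 3: trivializing and lifting.}
By \eqref{eq:alternative}, there is a unique shortest geodesic from $z$ to $\hat f\hat h(z)$. Hence $\hat f\hat h\in\Map_0(X)$. For the same reason $\sigma\in\Map_0(X)$. Let $\tau_b:X\to\hat E_b$ be the smooth family given by Lemma~\ref{lem:trivial}. The family $\sigma\hat f\tau_b$ is homotopic to the constant family $\id$ relative to $X_\infty$. Lifting this homotopy through $p$, starting at the identity of $\R^3$, we obtain a continuous family $u_b$ with
\[
pu_b=\sigma\hat f\tau_bp.
\]
Each $u_b$ commutes with the deck translations and is the identity on $\{\abs x\ge5\}$. Since $\hat f$ is standard over $\{\abs x>3\}$ and $\tau_b$ is bijective, $u_b$ sends $\{\abs x<5\}$ into itself. This proves \eqref{it:periodic}.

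The map $p$ is injective on $A$, and $p(A)$ misses the $C_i^+$. So $\tau_bp$ identifies $u_b^{-1}(A)$ with the part of $E_b^\circ$ over $p(A)$. Since $I:p(A)\to A$ is a diffeomorphism, projection identifies this part with $f_b^{-1}(A)$. Let $\Psi$ be the composite. That is,
\[
\tau_bp(z)=(pu_b(z),\Psi(b,z)).
\]
Then $f\Psi(b,z)=Ipu_b(z)=Ju_b(z)$, which is \eqref{it:copy}.

By \eqref{eq:alternative} and the choice of $\sigma$ and $\eta$, the homeomorphism $\sigma\hat h^{-1}\tau_b$ of $X$ is within $\eta'$ of $\sigma\hat f\tau_b$. Let $w$ be its lift that is within $\eta'$ of $u_b$. Then $w$ has the properties in \eqref{it:periodic}. Suppose that $u_b(z)\in\{\frac23\le\abs y\le\frac43\}$. By Step 1, $\tau_bp(z)=h^\circ(z'')$ for a point $z''$ within $\eta$ of $pu_b(z)$ with $hI(z'')=\Psi(b,z)$. This point lies in $p(A)$, where $\varphi$ and $\sigma$ are the identity. Thus $pw(z)=z''$. As $w(z)\in A$, we get $Jw(z)=I(z'')=h^{-1}\Psi(b,z)$.
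\end{proof}

\subsection{Unwrapping}

Next we use $J$ to insert the periodic maps into the handle. This changes the bundle, but only over $K_{1/2}$. Let $K'=6D^k\times2D^m$.

\begin{lemma}\label{lem:unwrap}
For each $\delta'>0$ there is a $\delta>0$ with the following property. For every $(\delta,O)$-map $f:E\to M$ there are a smooth bundle $E'$ over $B$ and a $(\delta',O')$-map $f':E'\to M$ such that $(E',f')$ and $(E,f)$ agree over $M\setminus K_{1/2}$. Moreover, for each $b$ there is a diffeomorphism $E_b\to E_b'$ which is the identity over $M\setminus K'$.
\end{lemma}

\begin{proof}
The open sets $U_1=M\setminus K_{3/4}$ and $U_2=\{\abs y<\frac32\}$ cover $M$. We may assume that every set of diameter at most $2\delta'$ lies in one of them. Apply Lemma~\ref{lem:wrap}, with $\eta'$ to be chosen below and with $\delta<\delta'$.

Let $Q=\{\abs y<2\}\subset U$. Form a smooth manifold $\Sigma$ from the disjoint union of $\R^3$ and $Q$ by identifying each $z\in\R^3$ with $\abs y>\frac12$ with $J(z)\in Q$. The complement of $\R^3$ in $\Sigma$ is the \emph{core} $\R^k\times\frac14D^m\subset Q$. Extend $u_b$ to $\bar u_b:\Sigma\to\Sigma$ by the identity on the core.

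This extension is continuous in $(b,z)$. To see this, let $b_n\to b$, and let $z_n\in\R^3$ converge in $\Sigma$ to a point of the core. The terms with $\abs x\ge5$ are fixed by $u_{b_n}$. For the remaining terms, both $z_n$ and $u_{b_n}(z_n)$ have $\abs x<5$. The distance between them is bounded by periodicity, so \eqref{eq:J} applies. In the same way, each $w$ in Lemma~\ref{lem:wrap}\eqref{it:w} extends to a homeomorphism $\bar w$ of $\Sigma$.

Let $V=\{(b,z)\in B\times\Sigma\mid\bar u_b(z)\in Q\}$. The maps $\bar u_b$ are the identity outside a fixed compact subset of $\Sigma$, so $(\pi,\bar u):V\to B\times Q$ is proper. The map $\bar u$ is standard over the interior of the core. Since $\lambda\le1$, it is also standard over $Q\cap\{\abs x>5\}$. Now
\[
Q\setminus K_{1/2}=A\cup(Q\cap\{\abs x>5\}).
\]
Over $A$, the map $\Psi$ identifies $(V,\bar u)$ with $(E,f)$. Over $Q\cap\{\abs x>5\}$ both maps are standard, so there is a unique identification, which must agree with $\Psi$ on the overlap. Glue $V$ to $f^{-1}(M\setminus K_{1/2})$ using these identifications. We obtain a family $E'$ with a map $f':E'\to M$. The map $(\pi,f')$ is proper, so $E'$ is a smooth bundle. By construction, $f'$ is standard over $O^+$.

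Fix $b$, a $\delta$-inverse $h$ of $f_b$, and the corresponding $w$. Define $g:E_b'\to M$ to be $h^{-1}$ over $U_1$ and $\bar w$ over $U_2$. These formulas agree over $\{\frac34<\abs y<\frac32\}$ by Lemma~\ref{lem:wrap}\eqref{it:w}. Over the rest of $U_1\cap U_2$ we have $\abs x>5$, and both formulas equal $f'$. Over $U_1$ we have $d(g,f_b')<\delta$. Over $U_2$ we have $d(g,f_b')<\delta'$ once $\eta'$ is small, by the uniform continuity of $J$. This is our choice of $\eta'$.

If two points have the same image under $g$, then their images under $f'$ are within $2\delta'$. So both points lie over $U_1$ or both lie over $U_2$, and hence they coincide. By invariance of domain, $g$ is a homeomorphism. It is a local diffeomorphism over $U_1$ and over $O^+$, and it equals $f'$ over $O^+$. By Theorem~\ref{thm:smoothing}, there is a diffeomorphism $g':E_b'\to M$ with $d(g',f_b')<\delta'$ that agrees with $g$ over $\overline{O'}\cup(M\setminus\Int K')$. Its inverse is a $\delta'$-inverse of $f_b'$. Finally, $(g')^{-1}h^{-1}:E_b\to E_b'$ is the identity over $M\setminus K'$.
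\end{proof}

\subsection{Returning to the original bundle}

A second use of the Splitting Theorem identifies $E'$ with $E$.

\begin{proof}[Proof of Proposition~\ref{prop:handle}]
Suppose that $k\le2$, and let $(E',f')$ be given by Lemma~\ref{lem:unwrap}. Fix a smooth solid torus $L\subset U$ whose interior contains $K'$, and a two-sided collar of $\partial L$ in $U\setminus K'$. For small $\delta$, each $\delta$-inverse $h$ restricts to a product chart over this collar. Theorem~\ref{thm:tori} gives a smooth family of tori in $E$. They bound the solid tori $L_b=h\varphi(L)$, and for small $\delta$,
\[
f_b^{-1}(K')\subset\Int L_b\quad\text{and}\quad f(L_b)\subset U.
\]
Consider the diffeomorphisms $E_b\to E_b'$ that are the identity outside $L_b$. By Lemma~\ref{lem:unwrap} there is at least one for each $b$. They form a bundle over $B$ whose fiber is the group of diffeomorphisms supported in a solid torus. By Theorem~\ref{thm:diff}\eqref{it:support}, this bundle has a section $\Theta:E\to E'$. Then $f'\Theta$ is a $(\delta',O')$-map. It agrees with $f$ outside the $L_b$, and it sends each $L_b$ into $U$.

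Suppose that $k=3$. Take $\delta\le\delta'$ so small that the $\delta$-neighborhood of $3D^3$ lies in $U$. Since $f$ is standard over $\{\abs x>1\}$, we have $f_b^{-1}(rD^3)=h(rD^3)$ for $1\le r\le3$ and every $\delta$-inverse $h$. Consider the diffeomorphisms $f_b^{-1}(3D^3)\to3D^3$ that agree with $f_b$ outside $f_b^{-1}(2D^3)$. The restriction of $h^{-1}$ is one of them. By Theorem~\ref{thm:diff}\eqref{it:support} they form a bundle with weakly contractible fibers, which has a section. Replace $f$ by this section over $3D^3$, and replace each $h$ on $3D^3$ by its inverse. The new map is a $(\delta,O\cup U)$-map, and it has the required properties.
\end{proof}

\section{Approximation}\label{sec:approximation}

In this section we apply Proposition~\ref{prop:handle} to the simplices of a fine triangulation. This gives our main result.

\begin{theorem}[Uniform Approximation Theorem]\label{thm:main}
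For each $\eps>0$ there is a $\delta>0$ with the following property. Let $E$ be a smooth bundle over a polyhedron, and let $f:E\to M$ be a continuous map such that each $f_b$ is at distance less than $\delta$ from a homeomorphism. Then there is a smooth trivialization $g:E\to M$ with $d(f,g)<\eps$.
\end{theorem}

\begin{proof}
Choose a smooth triangulation of $M$ and list its simplices $\sigma_1,\dots,\sigma_N$ in order of increasing dimension. Let $S_j$ be the open star of the barycenter of $\sigma_j$ in the barycentric subdivision. We take the triangulation so fine that each $S_j$ has diameter less than $\eps/4$. The set $S_j$ contains $\Int\sigma_j$ and misses $\sigma_i$ for $i<j$. Stars of distinct simplices of the same dimension are disjoint.

Starting from $O_0=\varnothing$, we choose open sets $O_j\supset\sigma_1\cup\dots\cup\sigma_j$ and charts $U^j\subset S_j$ by induction. Let $k=\dim\sigma_j$. The set $\sigma_j\setminus O_{j-1}$ is a compact subset of $\Int\sigma_j$. Identify $\Int\sigma_j$ with $\R^k$ so that this set lies in $\{\abs x<1\}$. Let $U^j=\R^k\times\R^{3-k}$ be a tubular neighborhood of $\Int\sigma_j$ in $S_j$ that is thin enough to have $\{\abs x\ge1\}\subset O_{j-1}$. For this chart and for $O=O_{j-1}$, the open set $O^+$ of Proposition~\ref{prop:handle} contains $\sigma_1\cup\dots\cup\sigma_j$. Let $O_j$ be an open neighborhood of this union with closure in $O^+$. Then $O_N=M$.

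Let $\delta_N=1$. For $j=N,\dots,1$, let $\delta_{j-1}$ be the constant given by Proposition~\ref{prop:handle} for $U^j$, $O_{j-1}$, $O_j$ and $\delta_j$. Let $\delta=\delta_0$. It depends only on $M$ and $\eps$.

By Theorem~\ref{thm:smoothing}, the given $f$ is a $(\delta_0,\varnothing)$-map. Applying Proposition~\ref{prop:handle} $N$ times, we obtain a $(1,M)$-map $g$, which is a smooth trivialization. At step $j$, a value of the map changes only if it lies in $U^j$, and then it remains in $U^j$. So each value changes at most once for each of the four dimensions. Therefore $d(f,g)<\eps$.
\end{proof}

Applying Theorem~\ref{thm:jakobsche} to each fiber separately, we obtain the following.

\begin{corollary}\label{cor:alpha}
Theorem~\ref{thm:main} remains true if its hypothesis on the fibers is replaced by the hypothesis that each $f_b$ is a $\delta$-equivalence from a closed $3$-manifold.
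\end{corollary}

We may also take a function space as the parameter space. Let
\[
\cN_\delta=\{f\in\Map(M,M)\mid d(f,\Homeo(M))<\delta\}.
\]
This is the $\delta$-neighborhood of $\CE(M)$.

\begin{theorem}[Continuous Approximation Theorem]\label{thm:continuous}
For each $\eps>0$ there are a $\delta>0$ and a map $s:\cN_\delta\to\Diff(M)$, continuous for the $C^\infty$ topology on $\Diff(M)$, such that $d(s(f),f)<\eps$ for all $f\in\cN_\delta$.
\end{theorem}

\begin{proof}
Let $\delta$ be given by Theorem~\ref{thm:main} for $\eps/2$. The space $\cN_\delta$ is open in $\Map(M,M)$, so it is a separable ANR. By~\cite{Hanner}, there are a polyhedron $B$ and continuous maps $\alpha:\cN_\delta\to B$ and $\beta:B\to\cN_\delta$ with $d(\beta\alpha(f),f)<\eps/2$ for all $f$. Apply Theorem~\ref{thm:main} to the map $B\times M\to M$ adjoint to $\beta$. We get a continuous map $\gamma:B\to\Diff(M)$ within $\eps/2$ of $\beta$. Let $s=\gamma\alpha$.
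\end{proof}

\section{Cell-like maps, bundles, and persistent homology}\label{sec:applications}

In this section we derive the remaining results of the introduction. Write $H=\Homeo(M)$. Note that $d(gh,g'h)=d(g,g')$ for all $h\in H$.

\subsection{Cell-like maps}

Recall that $H$ is locally contractible~\cite{Cernavskii,EK}. So there are a $\kappa>0$ and a homotopy $c_t(g)\in H$, defined for $d(g,\id)<\kappa$, with $c_0(g)=\id$ and $c_1(g)=g$. After replacing $c_t(g)$ by $c_t(\id)^{-1}c_t(g)$, we have $c_t(\id)=\id$. For $g,g'\in H$ with $d(g,g')<\kappa$, let
\begin{equation}\label{eq:path}
[g,g']_t=c_t(g'g^{-1})\,g,\qquad 0\le t\le1.
\end{equation}
This is a path from $g$ to $g'$ that depends continuously on its endpoints. Its diameter tends to $0$, uniformly, as $d(g,g')\to0$.

\begin{theorem}[Retraction Theorem]\label{thm:anr}
There are a $\delta>0$ and a retraction $r:\cN_\delta\to\CE(M)$ such that $d(r(f),f)\to0$ uniformly as $d(f,\CE(M))\to0$. Hence $\CE(M)$ is an ANR. Furthermore, there is a homotopy $F_t:\CE(M)\to\CE(M)$ such that $F_0=\id$ and $F_t$ takes values in $H$ for all $t>0$.
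\end{theorem}

\begin{proof}
For $j\ge1$, let $s_j:\cN_{\delta_j}\to\Diff(M)$ be given by Theorem~\ref{thm:continuous} for $\eps=2^{-j}\kappa$. We may assume that $\delta_j$ decreases strictly to $0$. For $f\in\cN_{\delta_{j+1}}$ and $0\le t\le1$, let
\[
s_{j+t}(f)=[s_j(f),s_{j+1}(f)]_t.
\]
Then $d(s_\tau(f),f)\to0$ as $\tau\to\infty$, uniformly over all $f$ for which it is defined.

Let $\delta=\delta_2$. Let $\theta:(0,\delta]\to[1,\infty)$ be the piecewise linear function with $\theta(\delta_{j+1})=j$. Define $r(f)=f$ for $f\in\CE(M)$, and
\[
r(f)=s_{\theta(d(f,H))}(f)\qquad\text{for }f\in\cN_\delta\setminus\CE(M).
\]
This map is continuous away from $\CE(M)$ and satisfies the stated estimate. The estimate implies continuity at the points of $\CE(M)$. A retract of the ANR $\cN_\delta$ is an ANR. For the last statement, let $F_t=s_{1/t}$ for $0<t\le1$.
\end{proof}

\begin{remark}\label{rem:homeo}
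The last statement says that $H$ is homotopy dense in $\CE(M)$. A homotopy dense subset of an ANR is an ANR. So Theorem~\ref{thm:anr} also contains the case of closed $3$-manifolds of the Homeomorphism Group Problem~\cite{West,BMSY}. That problem is local: it allows the constants to depend on the homeomorphism near which one works. The results above require a single $\delta$ for all of $H$, including sequences of homeomorphisms whose inverses are not equicontinuous.
\end{remark}

\subsection{Bundles with small transition functions}

Embed $M$ in a Euclidean space, and let $\rho$ be the projection of a tubular neighborhood onto $M$. There are constants $r_1>0$ and $\Lambda\ge1$ with the following property. If a finite set of maps $g_i$ to $M$ has diameter at most $r\le r_1$, then for all convex coefficients $a_i$ the \emph{average} $\rho(\sum_ia_ig_i)$ is defined and is within $\Lambda r$ of each $g_i$.

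\begin{corollary}\label{cor:cocycle}
There is an $r>0$, depending only on $M$, such that a smooth $M$-bundle over a polyhedron is smoothly trivial whenever it has an atlas whose transition functions move each point of $M$ by less than $r$.
\end{corollary}

\begin{proof}
Let $\delta$ be given by Theorem~\ref{thm:main} for $\eps=1$, and choose $r\le r_1$ with $\Lambda r<\delta$. Average the local trivializations using a partition of unity on the base. On each fiber the result is within $\Lambda r$ of a diffeomorphism, so Theorem~\ref{thm:main} applies.
\end{proof}

\subsection{Vietoris-Rips complexes}

Let $\VR_r$ be the realization, with the weak topology, of the simplicial complex of finite subsets of $H$ with diameter less than $r$. The metric space $H$ is not totally bounded, and the scales below do not depend on the homological degree.

\begin{corollary}\label{cor:rips}
There is an $R_0>0$ such that for each $0<R\le R_0$ and all sufficiently small $r>0$,
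\[
\operatorname{im}\bigl(H_j(\VR_r)\to H_j(\VR_R)\bigr)\cong H_j(\Homeo(M))\qquad\text{for all }j\ge0.
\]
\end{corollary}

\begin{proof}
A locally finite partition of unity subordinate to the open balls of radius $r/2$ gives a map $\alpha:H\to\VR_r$. For $R\le r_1$, averaging gives a map $\beta:\VR_R\to\Map(M,M)$. Let $\iota:\VR_r\to\VR_R$ be the inclusion.

Let $s$ and $\delta$ be given by Theorem~\ref{thm:continuous} for $\kappa/2$. Choose $R_0\le r_1$ with $(\Lambda+1)R_0<\min(\delta,\kappa/2)$. For $r\le R\le R_0$, the map $s\beta\iota\alpha$ moves each point of $H$ by less than $\kappa$, so by \eqref{eq:path} it is homotopic to the identity. Hence $\iota\alpha$ is injective on homology.

Now let $s'$ and $\delta'$ be given by Theorem~\ref{thm:continuous} for $R/4$, and suppose that $(\Lambda+1)r<\min(\delta',R/4)$. For $\xi\in\VR_r$, let $g=s'\beta\iota(\xi)$. All vertices of the carriers of $\xi$ and of $\alpha(g)$ are at distance less than $R/2$ from $g$, so they span a simplex of $\VR_R$. The linear homotopy gives $\iota\simeq\iota\alpha s'\beta\iota$. Therefore $\iota$ and $\iota\alpha$ have the same image in homology.
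\end{proof}

\end{document}
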